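\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def\sumstar{\sideset{}{^*}\sum}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bu}{\mathbf u}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}
\numberwithin{equation}{section}

\title{Poisson triple correlation for lattice points on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, on average over $n$, the integer points on the sphere
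$x^2+y^2+z^2=n$ have Poissonian triple correlation at the scale of the mean
spacing. At larger scales the same holds for almost all $n$. We deduce that the
averaged nearest neighbor law has density between $1-s$ and $1$, in agreement
with the density $e^{-s}$ conjectured by Bourgain, Rudnick and Sarnak.
\end{abstract}
\maketitle

\section{Introduction}

Let $\sigma$ be the rotation invariant probability measure on the unit sphere
$S^2$. A sequence of sets of $N\to\infty$ points on $S^2$ is equidistributed if
each fixed cap receives its share of the points, as measured by $\sigma$. This
holds both for independent random points and for very regular configurations.
To tell the two apart one has to look at distances of order $N^{-1/2}$, the mean
spacing. The basic statistics at that scale are the $k$-point correlations,
which count clusters of $k$ nearby points.

For arithmetic point sets the step from pairs to triples tends to be a large
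one. For example, the pair correlations of $\alpha n^2$ modulo $1$ and of the
spectrum of a flat torus were computed for almost all parameters in
\cite{RS,Sarnak}, and the work on their triple correlations in \cite{TW,ABR}
came more than twenty years later.

This article concerns sums of three squares. Write
\[
\cE(n)=\{x\in\Z^3:|x|^2=n\},\qquad N_n=\#\cE(n),\qquad \hat x=x/|x|,
\]
and call $n$ \emph{admissible} if $n\not\equiv0,4,7\Mod 8$. For such $n$
Siegel's theorem gives $N_n=n^{1/2+o(1)}$, and the points $\hat x$,
$x\in\cE(n)$, equidistribute on $S^2$ by \cite{Duke,DSP,GF}. Bourgain, Rudnick
and Sarnak \cite{BSR,BRS} put forward the hypothesis that these points behave
like independent random points at small scales too. In particular, let $d_x$ be
the distance from $\hat x$ to its nearest neighbor, and let $\mu_n$ be the
probability measure that gives mass $1/N_n$ to each of the numbers
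$N_nd_x^2/4$. They conjecture that
\begin{equation}\label{eq:conj}
\mu_n\longrightarrow e^{-s}\,ds
\end{equation}
as $n\to\infty$ through square free admissible integers.

The theoretical evidence at small scales comes from pairs of points. Under the
Generalized Riemann Hypothesis, it is shown in \cite{BRS} that the number of
close pairs is at most a constant times the random prediction, and hence that
every limit of the $\mu_n$ has a bounded density. Asymptotics for the number of
close pairs for almost all $n$ are announced in \cite{BSR,BRS}. The variance of
the number of points in a random cap or annulus, which is also a pair statistic,
has been studied by Humphries and Radziwi{\l}{\l} \cite{HR}, Shubin
\cite{Shubin} and, on average over $n$, Lutsko \cite{Lutsko}. For spheres in
$\Z^4$, Bourgain and Demeter \cite{BD} give an upper bound for the number of
close triples. We know of no earlier asymptotic formula for the triples in
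$\cE(n)$ at the mean spacing, even conditionally or on average over $n$.

Put $\rho_n=\sqrt{N_n/4\pi}$. For a continuous, compactly supported function $f$
on $S^2\times(\R^3)^{k-1}$, the $k$-point correlation of $\cE(n)$ is
\[
\cR_k(n;f)=\frac1{N_n}\sumstar_{x_1,\dots,x_k\in\cE(n)}
f\big(\hat x_1,\rho_n(\hat x_2-\hat x_1),\dots,\rho_n(\hat x_k-\hat x_1)\big),
\]
where $\sum^*$ runs over distinct points. For independent random points its
expectation tends to the Poisson value
\[
\cP_k(f)=\int_{S^2}\int_{(\zeta^\perp)^{k-1}}f(\zeta,\bu)\,d\bu\,d\sigma(\zeta).
\]
Our main result is that the averaged triple correlation takes this value.

\begin{thm}\label{thm:triple}
There is an absolute constant $\eta>0$ with the following property. Fix a
multiple $m_0$ of $8$, an admissible integer $a$, $k\in\{2,3\}$, and $f$ as
above. Then as $X\to\infty$, uniformly for $X^{1-\eta}\le H\le X$,
\[
\frac{m_0}{H}\sum_{\substack{X<n\le X+H\\ n\equiv a\Mod{m_0}}}\cR_k(n;f)
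=\cP_k(f)+o(1).
\]
\end{thm}

The case $k=2$ is much easier (cf.\ \cite[\S2]{BSR}), and we include it because
the applications need it.

Counting pairs does not give a lower bound for $\mu_n$ near the origin, because
the close pairs might all lie in a few large clusters. The triple correlation
rules this out.

\begin{thm}\label{thm:nn}
Let $X^{1-\eta}\le H\le X$, and let $\overline\mu$ be the average of $\mu_n$
over the square free admissible $n\in(X,X+H]$. For fixed $0\le s<t$ we have, as
$X\to\infty$,
\[
\int_s^t(1-r)\,dr+o(1)\le\overline\mu\big((s,t]\big)\le t-s+o(1),
\qquad
\overline\mu\big((s,\infty)\big)\le\frac1{1+s}+o(1).
\]
\end{thm}

Thus every weak limit of $\overline\mu$ is a probability measure whose density
is $1+O(s)$ at the origin, as \eqref{eq:conj} predicts. In particular the
lattice points do not repel each other.

As soon as the scale exceeds the mean spacing by a factor that tends to
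infinity, however slowly, we obtain a statement about individual spheres.

\begin{thm}\label{thm:almostall}
Let $\psi(n)\to\infty$. Along a density one subsequence of the admissible
integers we have, uniformly for $0<r\le2$ with $N_nr^2\ge\psi(n)$,
\[
\#\big\{\text{distinct } x,y,z\in\cE(n):|\hat y-\hat x|\le r,\
|\hat z-\hat x|\le r\big\}\sim N_n^3\Big(\frac{r^2}4\Big)^2 .
\]
\end{thm}

All three theorems are unconditional. We do not prove \eqref{eq:conj}, and at
the mean spacing itself we do not remove the average over $n$.

\subsection{Discussion of the proof}
Suppose that $n\asymp R^2$, so that neighboring points of $\cE(n)$ are at
distance about $Y=R^{1/2}$. The points $x$, $x+u$, $x+v$ lie on a common sphere
about the origin exactly when
\begin{equation}\label{eq:line}
2x\cdot u=-|u|^2,\qquad 2x\cdot v=-|v|^2 .
\end{equation}
Once we sum over $n$, these are the only conditions on $x$. For given $u,v$
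they define a line, whose lattice points are typically $|u\times v|\asymp Y^2$
apart. If $Y$ were much smaller than $R^{1/2}$, we could count the points with
$|x|\le R$ one line at a time. At the mean spacing a typical line has only
$O(1)$ such points, and the error on each line is as large as its main term.

We find cancellation among these errors by moving $v$ along a progression
$v_0+s\xi$, where $\xi$ is a short integer vector. The determinant
$q=\det(u,v,\xi)$ does not change, and \eqref{eq:line} gives a congruence of the
shape
\[
\xi\cdot x\equiv a\,\overline{(s-s_0)}+bs+c\Mod q .
\]
We are therefore led to incomplete Kloosterman sums, with modulus about $Y^2$
and length about $Y$. This is exactly the length at which completing the sum and
applying Weil's bound ceases to save anything.

Heath-Brown's $q$-analogue of van der Corput's method \cite{HB78,HB01} goes
below this length if $q$ has a factor of a suitable size, say a prime near
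$Y^{1/4}$. For a fixed $\xi$ most pairs $(u,v)$ have no such factor. However,
$\xi$ is at our disposal. We let it vary over a small family and show, by
Tur\'an's variance method \cite{Turan} (used much as in \cite{Katai}), that
nearly every pair $(u,v)$ has the expected number of favorable directions. This
saves a power of $Y$.

Two other points need care. The main term is sensitive to thin triangles, and to
those for which $u\times v$ is divisible by a large integer. We control these by
a divisibility condition that holds whenever \eqref{eq:line} is soluble. Also,
the scale in $\cR_k(n;f)$ depends on $N_n$, which fluctuates like
$\sqrt n\,L(1,\chi)$ for a quadratic character $\chi$. We therefore count with
$n$ in arithmetic progressions, and approximate $L(1,\chi)$ by a short Euler
product using a result of Granville and Soundararajan \cite{GS}.

\section{The set-up}

Throughout, $k\in\{2,3\}$, $e(t)=e^{2\pi it}$, the letters $p$ and $\ell$ denote
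primes, and $\eps>0$ is arbitrarily small. The \emph{content} of a nonzero
integer vector is the greatest common divisor of its coordinates. The groups
$\Z_p$ and $\Zh=\prod_p\Z_p$ carry their Haar probability measures.

Let $\alpha_p$ be the density of the image of Haar measure on $\Z_p^3$ under
$x\mapsto|x|^2=x\cdot x$. For odd $p$, Hensel's lemma gives
\[
\alpha_p(n)=1+\frac1p\Big(\frac{-n}p\Big)\ \text{ if }p\nmid n,\qquad
\alpha_p(n)=1-\frac1{p^2}\ \text{ if }p\,\|\,n,\qquad
\alpha_p(p^2n)=1-\frac1{p^2}+\frac{\alpha_p(n)}p .
\]
Also $\alpha_2(n)=\frac32,1,0$ according as $n\equiv1,2\Mod4$, $n\equiv3\Mod8$
or $n\equiv7\Mod8$, and $\alpha_2(4n)=\alpha_2(n)/2$. Hence each $\alpha_p$ is
continuous on $\Z_p$ and at most $\frac32$, and $|\alpha_p-1|\le1/p$ for odd
$p$. We use the classical formula (see \cite{Bateman})
\begin{equation}\label{eq:mass}
N_n=2\pi\sqrt n\prod_p\alpha_p(n),
\end{equation}
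where the primes are taken in increasing order.

Since $\int\alpha_p=1$, we have $\int\alpha_p^k=1+O(p^{-2})$. Therefore
$\mathfrak m_k=\prod_p\alpha_p(n)^k\,dn$ is a finite measure on $\Zh$. For a
periodic function $\phi$ on $\Z$ and a continuous, compactly supported function
$W$ on $(\R^3)^k$, put
\begin{align*}
S_k(\phi,W)&=\sum_{n\ge1}\phi(n)\sumstar_{x_1,\dots,x_k\in\cE(n)}
W(x_1,x_2-x_1,\dots,x_k-x_1),\qquad
\fS_k(\phi)=\int_{\Zh}\phi\,d\mathfrak m_k,\\
\fJ_k(W)&=\int_0^\infty(2\pi\sqrt t)^k\int_{(S^2)^k}
W\big(\sqrt t\,(\zeta_1,\zeta_2-\zeta_1,\dots,\zeta_k-\zeta_1)\big)\,
d\sigma^{k}(\zeta)\,dt .
\end{align*}
The theorems in the introduction will be deduced from the following count. It
holds at all scales up to, and a little beyond, the mean spacing $Y=R^{1/2}$.

\begin{thm}\label{thm:count}
There is an absolute constant $0<\delta<1$ with the following property. Let
$Y\ge2$ and $R\ge Y^{2-\delta}$. Let $|\phi|\le1$ have period $m\le Y^\delta$.
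Let $W(x,\bu)=V(x/R,\bu/Y)$, where $V$ is a $C^2$ function supported in
$\{|x|\le1,\ |u_i|\le1\}$ whose partial derivatives of order at most $2$ are
bounded by $1$. Then
\[
S_k(\phi,W)=\fS_k(\phi)\,\fJ_k(W)+O\big(R^{4-k}Y^{2k-2-\delta}\big).
\]
\end{thm}

Until the end of Section \ref{sec:vdc} we assume the hypotheses of this theorem.
We may suppose that $Y$ is large, and we write
\[
K=Y^\delta,\qquad\Delta=Y^{k-1}.
\]
In the notation $K^{O(1)}$ the exponent is bounded by an absolute constant that
does not depend on $\delta$. We take $\delta$ so small that the finitely many
such factors below are all at most $Y^{1/100}$, and then $\eps$ so small that
$Y^{\eps}\le K$.

For $\bu=(u_1,\dots,u_{k-1})$, let $w=u_1$ if $k=2$ and $w=u_1\times u_2$ if
$k=3$. Let $\cU$ be the set of integral $\bu$ with all $|u_i|\le Y$ and
$w\ne0$. For $\bu\in\cU$ let $g$ be the content of $w$, and put $w_0=w/g$, so
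that $g|w_0|\le\Delta$. When $w\neq0$ define
\[
\Pi(\bu)=\{x\in\R^3:2x\cdot u_i=-|u_i|^2\text{ for all }i\},\qquad
\cL(\bu)=\Pi(\bu)\cap\Z^3 .
\]
Three distinct points on a sphere are never collinear, so
\[
S_k(\phi,W)=\sum_{\bu\in\cU}\sum_{x\in\cL(\bu)}\phi(|x|^2)W(x,\bu).
\]
The set $\cL(\bu)$ is either empty or a translate of a lattice of rank $4-k$ and
covolume $|w_0|$. Let $\omega_\phi(\bu)$ be $0$ in the first case. In the second
case let it be $2^{k-1}g$ times the mean value of the periodic function
$\phi(|x|^2)$ on $\cL(\bu)$. Put
\[
I(\bu)=\frac1{2^{k-1}|w|}\int_{\Pi(\bu)}W(x,\bu)\,dx,\qquad
\cD(\bu)=\sum_{x\in\cL(\bu)}\phi(|x|^2)W(x,\bu)-\omega_\phi(\bu)I(\bu).
\]
Then $S_k=\sum\omega_\phi I+\sum\cD$, and Theorem \ref{thm:count} follows from
Propositions \ref{prop:main} and \ref{prop:error} below.

\section{Averaging over the differences}

In this section we evaluate the main term.

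\begin{prop}\label{prop:main}
We have
\[
\sum_{\bu\in\cU}\omega_\phi(\bu)I(\bu)
=\fS_k(\phi)\fJ_k(W)+O(R^{4-k}\Delta^2/K).
\]
\end{prop}

\subsection{Degenerate configurations}
We have $\omega_\phi I\ll R^{4-k}/|w_0|$, so the terms with small $w_0$ are the
dangerous ones. For $k=3$, every dyadic range of $|w_0|$ could contribute as
much as the main term if we ignored the condition $\cL(\bu)\ne\emptyset$.

\begin{lem}\label{lem:degenerate}
For $G\ge1$ we have
\begin{equation}\label{eq:trivial}
\#\{\bu\in\cU:|w_0|\le\Delta/G\}\ll\frac{\Delta^3}G,\qquad
\sum_{\bu\in\cU}\frac1{|w_0|}\ll\Delta^2\log Y,
\end{equation}
and
\begin{equation}\label{eq:tail}
\sum_{\substack{\bu\in\cU,\ \cL(\bu)\ne\emptyset\\ |w_0|\le\Delta/G}}
\frac1{|w_0|}\ll\Delta^2Y^\eps G^{-1/4}.
\end{equation}
\end{lem}

\begin{proof}
A given $w_0$ arises from $\ll(\Delta/|w_0|)^{k-1}$ elements of $\cU$. This is
clear for $k=2$. For $k=3$ the lattice $L=w_0^\perp\cap\Z^3$ has covolume
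$|w_0|$. If it contains two independent vectors of length at most $Y$, then it
contains $\ll Y^2/|w_0|$ vectors of length at most $Y$, which proves the claim.
Summing over $w_0$ gives \eqref{eq:trivial}, and also \eqref{eq:tail} for $k=2$.

Now let $k=3$, $\bu=(u,v)$ and $x\in\cL(\bu)$. Let $d_1,d_2,d_3$ be the contents
of $u$, $v$, $u-v$. Write $u=d_1u_0$, complete $u_0$ to a basis $u_0,b$ of $L$,
and write $v=\beta u_0+\gamma b$. Then
\[
g=d_1|\gamma|,\qquad d_2=(\beta,\gamma),\qquad d_3=(\beta-d_1,\gamma).
\]
Since $2x\cdot u_0=-d_1|u_0|^2$, we have
$0=2x\cdot v+|v|^2\equiv\beta(\beta-d_1)|u_0|^2\Mod\gamma$. Consequently
\begin{equation}\label{eq:divides}
g\mid d_2d_3|u|^2 .
\end{equation}

We also need that, for $A,B\ge1$,
\begin{equation}\label{eq:orth}
\#\{a,c\in\Z^3\setminus\{0\}:a\cdot c=0,\ |a|\le A,\ |c|\le B\}
\ll(AB)^{2+\eps}.
\end{equation}
Indeed, if some $a_ic_i\ne0$, then the other four coordinates determine this
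product and we use the divisor bound. Otherwise $a$ and $c$ have disjoint
supports, which leaves $\ll A^2B+AB^2$ choices.

Let $D=G^{1/4}$ and $1\le B\le Y^2/G$. We count the pairs with
$\cL(u,v)\ne\emptyset$ and $B/2<|w_0|\le B$.

Suppose first that one of $u,v,u-v$ equals $da$, with $a$ integral and $d>D$.
By \eqref{eq:orth} there are $\ll(YB/d)^2Y^\eps$ choices for $(a,w_0)$, and then
$\ll Y^2/B$ choices for $(u,v)$. Summing over $d$ gives $\ll Y^{4+\eps}B/D$
pairs.

Suppose next that all $d_i\le D$, and that $A/2<|u|\le A$ with $A\le Y$. There
are $\ll(AB)^2Y^\eps$ choices for $(u,w_0)$, and then $\ll D^2Y^\eps$ choices
for $g$ by \eqref{eq:divides}. The equation $u\times v=gw_0$ determines $v$ up
to a multiple of $u_0$, which leaves $\ll YD/A$ choices. Summing over dyadic $A$
gives $\ll Y^{2+\eps}B^2D^3\ll Y^{4+\eps}BD^3/G$ pairs.

Both counts are $\ll Y^{4+\eps}BG^{-1/4}$, and \eqref{eq:tail} follows by
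summing over dyadic $B$.
\end{proof}

\subsection{The singular series}
For a multiple $M$ of $m$ put
\[
\omega^{(M)}_\phi(\bu)=M^{k-4}
\sum_{\substack{x\in(\Z/M\Z)^3\\ 2x\cdot u_i\equiv-|u_i|^2\Mod M\ \forall i}}
\phi(|x|^2).
\]
This function has period $M$ and is bounded by $M^2$. We claim that
\begin{equation}\label{eq:periodic}
\omega_\phi(\bu)=\omega_\phi^{(M)}(\bu)\qquad\text{if }4gm\mid M.
\end{equation}
By the Smith normal form, unimodular changes of variables bring the equations
for $\Pi(\bu)$ to the form $a_iy_i=b_i$, $1\le i\le k-1$, with
$\prod a_i=2^{k-1}g$. If some $a_i\nmid b_i$, both sides of \eqref{eq:periodic}
vanish. Otherwise the congruences have $2^{k-1}gM^{4-k}$ solutions. These
satisfy $y_i\equiv b_i/a_i\Mod m$, and their remaining coordinates are free. This
proves the claim.

For $\bu\in\Zh^{3k-3}$ and a positive integer $d$, we write $g=d$ if the
coordinates of $w$ generate the ideal $d\Zh$. The same argument over each $\Z_p$
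shows that
\[
c_d(\phi)=\int_{\Zh^{3k-3}}1_{g=d}\;\omega^{(M)}_\phi(\bu)\,d\bu
\]
is the same for all multiples $M$ of $4dm$. Note that $|c_d(\phi)|\le c_d(1)$.

\begin{lem}\label{lem:equi}
Let $F$ be supported in $\{|u_i|\le Y\}$, bounded by $1$, and Lipschitz with
constant $1/Y$. Then for every $d\ge1$,
\[
\sum_{\bu\in\cU,\ g=d}\omega_\phi(\bu)F(\bu)
=c_d(\phi)\int F(\bu)\,d\bu+O\big((dm)^3\Delta^3Y^{-1/4}\big).
\]
\end{lem}

\begin{proof}
Let $M=4dm$ and $E=Y^{1/3}$. By \eqref{eq:periodic} we may replace $\omega_\phi$
by $\omega_\phi^{(M)}$. On both sides we then replace $1_{g=d}$ by
$\sum_{l\le E}\mu(l)1_{dl\mid w}$, and on the left we sum over all integral
$\bu$.

On the left this changes the indicator by $O(Y^\eps)$ at the points with $g>E$.
There are $\ll\Delta^3/E$ of these by \eqref{eq:trivial}. It also changes the
indicator by $O(E)$ at the $O(\Delta^3/Y)$ points with $w=0$. On the right, the
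set where $p\mid w$ has measure at most $2p^{-2}$, so $c_d(\phi)$ changes by
$\ll M^2E^{-1+\eps}$.

The function $1_{dl\mid w}\,\omega^{(M)}_\phi$ has period $Ml$. Its sum against
$F$ is therefore its mean value times $\int F$, with an error
$O(M^2\Delta^3\cdot Ml/Y)$. Summing over $l\le E$ completes the proof.
\end{proof}

\begin{lem}\label{lem:series}
For $G\ge2$ we have $\sum_{d\le G}c_d(\phi)=\fS_k(\phi)+O(G^{-1/5})$.
\end{lem}

\begin{proof}
We first bound the tail. Apply Lemma \ref{lem:equi} with $\phi=1$, $m=1$, a
rescaled nonnegative bump function $F$, and $G^{20}$ in place of $Y$. We have
$\omega_1(\bu)\le4\Delta/|w_0|$, and $g>G$ implies $|w_0|\le\Delta/G$. So
\eqref{eq:tail} gives
\[
\sum_{G<d\le2G}c_d(1)\ll G^{-1/4+\eps}+G^{-1}.
\]
It remains to show that $\sum_dc_d(\phi)=\fS_k(\phi)$.

For $n\in\Z_p$ let $\lambda_{n,r}$ be the measure
$p^r1_{|x|^2\equiv n\Mod{p^r}}\,dx$ on $\Z_p^3$. Its mass is an average of
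$\alpha_p$, so is at most $\frac32$. If $n\ne0$, then by Hensel's lemma
$\lambda_{n,r}$ converges weakly, as $r\to\infty$, to a measure $\lambda_n$ of
mass $\alpha_p(n)$. This limit has a density on the smooth surface $|x|^2=n$, so
it gives no mass to points or lines. By dominated convergence the measures
\[
\nu_{p,r}=\int_{\Z_p}\lambda_{n,r}^{\otimes k}\,dn
=p^{r(k-1)}1_{|x_1|^2\equiv\dots\equiv|x_k|^2\Mod{p^r}}\,dx_1\cdots dx_k
\]
converge weakly to $\nu_p=\int\lambda_n^{\otimes k}\,dn$. In the coordinates
$x=x_1$, $u_i=x_{i+1}-x_1$ we have $\nu_p(w=0)=0$.

The image of $\nu_{p,r}$ under $(x,\bu)\mapsto\bu$ has density
$\omega_1^{(p^r)}$, which equals $1$ where $p\nmid2w$. Since $\nu_p$ has mass
$1+O(p^{-2})$, it follows that $\nu_p(p\mid w)\ll p^{-2}$. By the
Borel--Cantelli lemma, almost every point for $\nu=\prod_p\nu_p$ satisfies $g=d$
for some positive integer $d$. The image of $\nu$ under $|x|^2$ is
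$\mathfrak m_k$, and so
\[
\fS_k(\phi)=\sum_{d\ge1}\int1_{g=d}\;\phi(|x|^2)\,d\nu .
\]

The $d$th term is $c_d(\phi)$. Indeed, in both quantities a prime $p\nmid2dm$
contributes the Haar measure of $\{p\nmid w\}$. At the finitely many other
primes the integrand is locally constant. So we may replace $\nu_p$ by
$\nu_{p,r}$ there and let $r\to\infty$, and for large $r$ this gives the
definition of $c_d(\phi)$ with $M=\prod_{p\mid2dm}p^r$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}
Let $G=K^8$. Fix a smooth function $\chi:\R\to[0,1]$ that equals $0$ on
$(-\infty,1]$ and $1$ on $[2,\infty)$, and put
$I_G(\bu)=\chi(G|w|/\Delta)I(\bu)$. If $g>G$ or $I\ne I_G$, then
$|w_0|\le2\Delta/G$. Hence by \eqref{eq:tail},
\[
\sum_{\bu\in\cU}\omega_\phi I
=\sum_{d\le G}\ \sum_{\bu\in\cU,\ g=d}\omega_\phi I_G+O(R^{4-k}\Delta^2/K).
\]

In the region $|w|\ge\Delta/G$, moving $\bu$ by a small distance $tY$ turns
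$\Pi(\bu)$ through an angle $\ll K^{O(1)}t$. It moves the point of $\Pi(\bu)$
nearest the origin by $\ll K^{O(1)}tY\le K^{O(1)}tR$. Therefore $I_G$ is
$O(K^{O(1)}R^{4-k}/\Delta)$ times a function to which Lemma \ref{lem:equi}
applies, and the double sum equals
\[
\sum_{d\le G}c_d(\phi)\int I_G(\bu)\,d\bu
+O\big(K^{O(1)}R^{4-k}\Delta^2Y^{-1/4}\big).
\]
The function $|w|^{-3/2}$ of $\bu$ is locally integrable, and
$I\ll R^{4-k}/|w|$. So $\int|I|\ll R^{4-k}\Delta^2$ and
$\int|I-I_G|\ll R^{4-k}\Delta^2G^{-1/2}$.

Finally, $\int I(\bu)\,d\bu=\fJ_k(W)$ by the coarea formula. Both sides are the
integral of $W$ against the Leray measure on $|x_1|^2=\dots=|x_k|^2$. On the
left one fixes $\bu$, and $2^{k-1}|w|$ is the Jacobian of
$x\mapsto(2x\cdot u_i)_i$. On the right one fixes $t=|x_1|^2$, and the Leray
measure of the sphere $|x|^2=t$ is $2\pi\sqrt t\,\sigma$. The proposition now
follows from Lemma \ref{lem:series}. \qed

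\section{Applying the $q$-van der Corput method}\label{sec:vdc}

We now show that the errors $\cD(\bu)$ cancel.

\begin{prop}\label{prop:error}
We have $\sum_{\bu\in\cU}\cD(\bu)\ll R^{4-k}\Delta^2/K$.
\end{prop}

We first dispose of the easy cases. Let $k=2$. If $\cL(u)$ is nonempty, it is a
union of cosets of $m(u^\perp\cap\Z^3)$, and $\phi(|x|^2)$ is constant on each
coset. This lattice contains two independent vectors of length at most $mY$, so
it has a fundamental domain of diameter $\ll mY\le R$. Comparing sums with
integrals gives $\cD(u)\ll mYR/|w_0|$, and the proposition follows from
\eqref{eq:trivial}.

From now on $k=3$ and $\bu=(u,v)$. If $\cL(u,v)$ is nonempty, it is a union of
$m$ arithmetic progressions on which $\phi(|x|^2)$ is constant. The total
variation of $W$ along $\Pi(u,v)$ is $O(1)$, so
\begin{equation}\label{eq:Dtrivial}
\cD(u,v)\ll K .
\end{equation}
This proves the proposition if $R\ge K^2Y^2$. We may therefore assume that
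\begin{equation}\label{eq:range}
Y^2/K\le R\le K^2Y^2,
\end{equation}
and it suffices to prove that $\sum\cD\ll Y^6/K^2$.

\subsection{Short Kloosterman sums}
By a \emph{Kloosterman phase} modulo an odd prime $\ell$ we mean a function
\[
B_\ell(s)=1_{s\not\equiv s_0\Mod\ell}\;
e\Big(\frac{a\,\overline{(s-s_0)}+bs+c}{\ell}\Big),\qquad\ell\nmid a,
\]
where the bar denotes the inverse modulo $\ell$. The next lemma is the simplest
case of Heath-Brown's method \cite{HB01}. We include the proof.

\begin{lem}\label{lem:vdc}
Let $q_2$ be odd, square free and coprime to $q_1$, and let $L\ge q_1$. Let
$|A|\le1$ have period $q_1$, and let $B=\prod_{\ell\mid q_2}B_\ell$ be a product
of Kloosterman phases. For any set $\mathcal I$ of at most $L$ consecutive
integers,
\[
\Big|\sum_{s\in\mathcal I}A(s)B(s)\Big|^2
\ll q_2^\eps L\big(q_1+q_2^{1/2}+Lq_2^{-1/2}\big).
\]
\end{lem}

\begin{proof}
Let $T=\lfloor L/q_1\rfloor$. Shift $s$ by $q_1r$, average over $1\le r\le T$,
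and apply the Cauchy--Schwarz inequality to remove $A(s)$. The left side is then
\[
\ll Lq_1+\frac LT\sum_{1\le d\le T}\ \max_{\mathcal I'}
\Big|\sum_{s\in\mathcal I'}B(s+q_1d)\overline{B(s)}\Big|,
\]
where $\mathcal I'$ runs over sets of at most $L$ consecutive integers.

If $\ell\nmid d$, then for every $h$ the rational function
$a/(t+q_1d)-a/t+ht$ modulo $\ell$ has two distinct simple finite poles. By
Weil's bound for rational functions (see \cite{MM}), the corresponding complete
exponential sum is at most $4\sqrt\ell$ in absolute value. For $\ell\mid d$ we
use the trivial bound $\ell$. Completion therefore bounds the inner sum by
$\ll(1+L/q_2)q_2^{1/2+\eps}(d,q_2)^{1/2}$. The lemma follows since
$\sum_{d\le T}(d,q_2)\ll Tq_2^\eps$.
\end{proof}

\subsection{Choosing a direction}
Put
\[
J=\lfloor K^7\rfloor,\qquad P=Y^{1/4},\qquad
\Lambda=\sum_{P<p\le2P}\frac1p\asymp\frac1{\log Y},\qquad \xi_j=(1,j,0).
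\]
Let $\varpi(q)$ be the number of primes in $(P,2P]$ that divide $q$, and define
\[
\Omega(u,v)=\frac1{J\Lambda}\sum_{1\le j\le J}\varpi(\xi_j\cdot w).
\]

\begin{lem}\label{lem:turan}
We have $\sum_{(u,v)\in\cU}|\Omega(u,v)-1|\ll Y^6/K^3$.
\end{lem}

\begin{proof}
Let $P<p\le2P$, and let $u,v$ be uniformly distributed modulo $p$. The prime $p$
divides $\xi_j\cdot w$ exactly when $u$ and $v$ are dependent modulo $\xi_j$.
This has probability $1/p+O(p^{-2})$.

If $i\ne j$, then $\xi_i$ and $\xi_j$ are independent modulo $p$, because $J<P$.
So the conditions $p\mid\xi_i\cdot w$ and $p\mid\xi_j\cdot w$ together confine
$w$ to a line. This has probability $O(p^{-2})$, since $w\equiv0$ has
probability $O(p^{-2})$ and all nonzero values of $w$ are equally likely.

Conditions at different primes are independent. Each residue class to a modulus
at most $4P^2$ contains its share of the integer points of $[-Y,Y]^6$, up to a
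factor $1+O(1/P)$. Hence over this cube $\Omega$ has mean $1+O(1/P)$, and
$\Omega^2$ has mean at most
\[
1+O\Big(\frac1P+\frac1{J\Lambda}+\frac1{P\Lambda}\Big)=1+O(K^{-6}).
\]
The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

Now fix $j\le J$ and write $\xi=\xi_j$. The map $u\mapsto u'=(u_2-ju_1,u_3)$,
where subscripts now denote coordinates, identifies $\Z^3/\Z\xi$ with $\Z^2$. We
put
\[
q=\xi\cdot w=\det(u',v').
\]
For $q\ne0$, let $q^\flat$ be the product of the primes $\ell\,\|\,q$ that
divide neither $|u|^2$ nor any of the vectors $u'$, $v'$, $u'-v'$. Call $(u,v)$
\emph{good} if $q\ne0$ and $q^\flat\ge Y^2K^{-450}$. Both $q$ and $q^\flat$ are
constant on each \emph{fiber} $\{(u,v_0+s\xi):s\in\Z\}$.

\begin{lem}\label{lem:good}
All but $O(Y^6/K^4)$ elements of $\cU$ are good, and only $O(Y^5)$ have $q=0$.
\end{lem}

\begin{proof}
Let $Z=2JY$ and $D=K^{100}$. We count in the coordinates
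$(u_1,u',v_1,v')\in[-Z,Z]^6$. By the divisor bound, $q$ takes each value
$\ll Z^{4+\eps}$ times. This proves the second claim.

It also shows that only $\ll Z^{6+\eps}D^{-1/2}$ pairs have $|q|\le Y^2/D$, or
have $q$ divisible by a square full number greater than $D$. Among the other
pairs, $\ll Z^6D^{-1/2}$ are such that one of $u',v',u'-v'$ has content greater
than $D^{1/2}$.

Suppose that none of this happens, but $(q,|u|^2)=d>D$. Given $u$, there are
$\ll Z^\eps$ choices for $d$. The condition $d\mid q$ puts $v'$ in a sublattice
of $\Z^2$ of index at least $D^{1/2}$, which has $\ll Z^2D^{-1/2}+Z$ points in
$[-Z,Z]^2$.

Altogether we have excluded $\ll Z^{6+\eps}D^{-1/2}\ll Y^6/K^4$ pairs. The rest
satisfy $q^\flat\ge|q|D^{-7/2}\ge Y^2D^{-9/2}$, so they are good.
\end{proof}

\subsection{Summing along a fiber}

\begin{lem}\label{lem:fiber}
Let $\mathcal F$ be the intersection of $\cU$ with a good fiber on which
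$\varpi(q)\ge1$. Then
\[
\sum_{(u,v)\in\mathcal F}\cD(u,v)
\ll K^{O(1)}Y^{15/16}+K^{-4}\sum_{(u,v)\in\mathcal F}g .
\]
\end{lem}

\begin{proof}
Write $v=v_0+s\xi$. We parametrize the line $\Pi(u,v)$ by $\tau=\xi\cdot x$. By
Cramer's rule,
\[
x(\tau,s)=\frac{z(\tau,s)}{2q},\qquad
z(\tau,s)=2\tau\,u\times v-|u|^2\,v\times\xi+|v|^2\,u\times\xi .
\]
The coordinates of $z$ are polynomials in $\tau,s$ with integer coefficients.
For integers $\tau,s$, let $F(\tau,s)=\phi(|x(\tau,s)|^2)$ if
$z(\tau,s)\equiv0\Mod{2q}$, and $F(\tau,s)=0$ otherwise. Then $F$ has period
$M=2m|q|$ in each variable.

Put $\Psi(\tau,s)=W(x(\tau,s),u,v_0+s\xi)$. Poisson summation gives
\[
\sum_{x\in\cL(u,v)}\phi(|x|^2)W(x,u,v)=\sum_{\tau\in\Z}F(\tau,s)\Psi(\tau,s)
=\sum_{h\in\Z}\gamma_h(s)E_h(s),
\]
where
\[
\gamma_h(s)=\frac1M\int_\R\Psi(\tau,s)e(-h\tau/M)\,d\tau,\qquad
E_h(s)=\sum_{\tau\bmod M}F(\tau,s)e(h\tau/M).
\]
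The term $h=0$ is the weighted density of $\cL(u,v)$ on its line, times the
integral of $W$ along that line. This is $\omega_\phi I$, so
$\cD(u,v)=\sum_{h\ne0}\gamma_h(s)E_h(s)$.

\emph{The analytic factor.} By \eqref{eq:range} and goodness, each of $|q|$,
$M$, $R$ is within a factor $K^{O(1)}$ of $Y^2$. On the support of $\Psi$ we
have $|\tau|\le|\xi|R$, and $s$ lies in an interval of length at most $2Y$.
There
\[
\partial_\tau x=\frac wq\ll K^{O(1)},\qquad
\partial_sx=\frac{(\tau+v\cdot\xi)\,u\times\xi}{q}\ll K^{O(1)}\frac RY .
\]
Integrating by parts twice, and differentiating under the integral sign, we
obtain
\begin{equation}\label{eq:gamma}
\gamma_h(s)\ll K^{O(1)}h^{-2},\qquad\gamma_h'(s)\ll K^{O(1)}/Y .
\end{equation}
For fixed $s$, the integers $\tau$ with $x(\tau,s)\in\Z^3$ lie in a single class
modulo $|q|/g$, so $|E_h(s)|\le2mg$. Hence there is $\mathcal H=K^{O(1)}$ such
that the terms with $|h|>\mathcal H$ contribute $\ll K^{-4}g$ to $\cD(u,v)$.

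\emph{The arithmetic factor.} Fix $h$ with $0<|h|\le\mathcal H$. Let $q_*$ be
the product of the primes that divide $q^\flat$ but not $2mh$, and let
$q_0=M/q_*$. Then $(q_0,q_*)=1$ and $q_0\ll K^{O(1)}$. We have
\[
F(\tau,s)=F_0(\tau,s)\prod_{\ell\mid q_*}1_{z(\tau,s)\equiv0\Mod\ell},
\]
where $|F_0|\le1$ has period $q_0$ in each variable. Indeed, $z$ modulo $q_0$
determines whether $2q/q_*$ divides $z$, and since $(q_*,m)=1$ it also
determines $z/2q$ modulo $m$. By the Chinese remainder theorem,
\[
E_h(s)=A_0(s)\prod_{\ell\mid q_*}B_\ell(s),\qquad
B_\ell(s)=\sum_{\substack{\tau\bmod\ell\\ z(\tau,s)\equiv0\Mod\ell}}
e(h_\ell\tau/\ell),
\]
where $|A_0|\le q_0$ has period $q_0$, and $\ell\nmid h_\ell$.

We claim that each $B_\ell$ is a Kloosterman phase. Since $\ell\mid q^\flat$,
we have $v'\equiv\lambda u'\Mod\ell$ for some $\lambda\not\equiv0,1$. Thus
\[
v\equiv\lambda u+t\xi\Mod\ell,\qquad t=s-s_0,
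\]
where $\lambda$ and $s_0$ do not depend on $s$. It follows that
$z\equiv(2\tau t-\lambda|u|^2+|v|^2)\,u\times\xi$. Also $u\times\xi\not\equiv0$,
because $u'\not\equiv0$. So the condition $z\equiv0$ is equivalent to
\[
2\tau t\equiv\lambda(1-\lambda)|u|^2-2\lambda t\,u\cdot\xi-t^2|\xi|^2\Mod\ell .
\]
Here $\lambda(1-\lambda)|u|^2\not\equiv0$. There is therefore no solution if
$t\equiv0$, and otherwise the only solution is
\[
\tau\equiv\overline{2t}\,\lambda(1-\lambda)|u|^2-\lambda\,u\cdot\xi
-\overline2\,t|\xi|^2\Mod\ell .
\]
This proves the claim.

By hypothesis $q$ has a prime factor $p\in(P,2P]$. Since $p>q_0$, it divides
$q_*$. We apply Lemma \ref{lem:vdc} with
\[
q_1=q_0p,\qquad q_2=q_*/p,\qquad A=A_0B_p/q_0,\qquad L=3Y .
\]
Then $q_1$ and $q_2$ are within a factor $K^{O(1)}$ of $Y^{1/4}$ and $Y^{7/4}$
respectively. So the sum of $E_h(s)$ over any set of at most $3Y$ consecutive
integers is $\ll K^{O(1)}Y^{15/16}$. By \eqref{eq:gamma} and partial summation,
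the same bound holds for $\sum_s\gamma_h(s)E_h(s)$. Summing over
$0<|h|\le\mathcal H$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:error}}
By \eqref{eq:Dtrivial} and Lemma \ref{lem:turan},
\[
\sum_{(u,v)\in\cU}\cD(u,v)=\frac1{J\Lambda}\sum_{1\le j\le J}\
\sum_{(u,v)\in\cU}\varpi(\xi_j\cdot w)\cD(u,v)+O(Y^6/K^2).
\]
Since $1/\Lambda\ll K$, it suffices to show that each inner sum is
$\ll Y^6/K^3$.

We have $\varpi(0)\ll P$, and $\varpi(q)\ll1$ for $0<|q|\le Y^3$. So by
\eqref{eq:Dtrivial} and Lemma \ref{lem:good}, the pairs that are not good
contribute $\ll Y^6/K^3$. The good pairs lie on $\ll JY^5$ fibers, and
$\varpi(q)$ is constant on each of them. By \eqref{eq:trivial} we have
$\sum_{\cU}g\le Y^2\sum_{\cU}1/|w_0|\ll Y^6\log Y$. Hence Lemma \ref{lem:fiber}
bounds the contribution of the good pairs by
\[
K^{O(1)}Y^{6-1/16}+K^{-4}Y^6\log Y\ll Y^6/K^3 .
\]
This proves the proposition, and with it Theorem \ref{thm:count}. \qed

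\section{Proof of Theorem \ref{thm:triple}: Rescaling by the number of points}

We take $\eta=\delta/20$. By linearity, and by approximation from above and
below, we may assume that $f$ is smooth and nonnegative.

Fix a small $\kappa>0$ such that $z=\kappa^{-3}>m_0$. The functions $\alpha_p$
are continuous, and positive on the admissible classes. So we can fix a multiple
$m$ of $m_0$, composed of the primes $p\le z$, with the following property: on
each class $b\Mod m$ in $\Zh$ with $b\equiv a\Mod{m_0}$, we have
\[
\prod_{p\le z}\alpha_p(n)=\fa_b(1+O(\kappa))
\]
for some constant $\fa_b>0$. Fix such a class and let $1_b$ be its indicator
function. Then
\begin{equation}\label{eq:class}
\fS_k(1_b)=\frac{\fa_b^k}{m}(1+O(\kappa)).
\end{equation}
Let $\widetilde\cR_k(n;f)$ be defined like $\cR_k(n;f)$, but with $N_n$ replaced
by $\widetilde N_n=2\pi\fa_b\sqrt n$, both in the factor $1/N_n$ and in
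$\rho_n$. We will evaluate the average of $\widetilde\cR_k$ and then compare it
with that of $\cR_k$.

In this section $X$ is large in terms of $\kappa$. Implied constants may depend
on $f$, but they do not depend on $\kappa$ or $b$ unless this is indicated. The
symbol $\sum'$ denotes a sum over $X<n\le X+H$ with $n\equiv b\Mod m$.

\subsection{Consequences of the counting theorem}
Fix a smooth function $\Phi$ supported in $[-\frac12,2]$, and let
\[
W(x,\bu)=\Phi\Big(\frac{|x|^2-X}H\Big)\frac1{2\pi\fa_b|x|}\,
f\Big(\hat x,\sqrt{\frac{\fa_b}{2|x|}}\;\bu\Big).
\]
Then $S_k(1_b,W)=\sum_n1_b(n)\Phi((n-X)/H)\widetilde\cR_k(n;f)$. The function
$W$ is $O_{\kappa,\Phi}(X^{2\eta-1/2})$ times a weight allowed in Theorem
\ref{thm:count}, with $R=2\sqrt X$ and $Y\asymp_\kappa X^{1/4}$. The resulting
error term is $O_{\kappa,\Phi}(X^{1+2\eta-\delta/4})=o(H)$.

Replacing the sphere near $\zeta_1$ by its tangent plane, we find that
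\[
\fJ_k(W)=H\fa_b^{-k}\Big(\cP_k(f)\int\Phi+o(1)\Big).
\]
Now let $\Phi$ approximate the indicator function of $(0,1]$ from above and
below. By \eqref{eq:class},
\begin{equation}\label{eq:tilde}
{\sum}'\,\widetilde\cR_k(n;f)=\frac Hm\big(\cP_k(f)+O(\kappa)\big).
\end{equation}

Next let $T(n;Y)$ be the number of $k$-tuples of distinct points of $\cE(n)$
with all $|x_i-x_1|\le Y$. Suppose that $Y=X^{1/4+o(1)}$. Suppose also that
$\phi\ge0$ is a sum of $X^{o(1)}$ functions, each bounded by $X^{o(1)}$ and of
period $X^{o(1)}$. We apply Theorem \ref{thm:count} to each of these functions,
with one smooth majorant $W$ for the conditions $X<|x|^2\le X+H$ and
$|u_i|\le Y$. This gives
\begin{equation}\label{eq:upper}
\sum_{X<n\le X+H}\phi(n)T(n;Y)
\ll H\sqrt X\Big(\frac{Y^2}{\sqrt X}\Big)^{k-1}\big(\fS_k(\phi)+X^{-\eta}\big).
\end{equation}

\subsection{Exceptional radii}
Let $y=(\log8X)^{100}$, and put $\theta=|\theta_1|+\theta_2$, where
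\[
\theta_1(n)=\sum_{z<p\le y}\frac1p\Big(\frac{-n}p\Big),\qquad
\theta_2(n)=\sum_{z<p\le y}\frac{1_{p\mid n}}p .
\]

\begin{lem}\label{lem:euler}
For all but $O(X^{3/5})$ of the integers $n\in(X,2X]$ with $n\equiv b\Mod m$, we
have $\log(N_n/\widetilde N_n)\ll\kappa+\theta(n)$.
\end{lem}

\begin{proof}
We use \cite[Proposition 2.2]{GS}, which goes back to Elliott. It states that
for fixed $A\ge1$, all but at most $Q^{2/A+o(1)}$ primitive characters $\chi$ of
conductor at most $Q$ satisfy
\[
L(1,\chi)=\Big(1+O\Big(\frac1{\log\log Q}\Big)\Big)
\prod_{p\le(\log Q)^A}\Big(1-\frac{\chi(p)}p\Big)^{-1}.
\]
Take $Q=8X$ and $A=100$, and let $\chi$ be the character of $\Q(\sqrt{-n})$.
Each character arises from at most $\sqrt{2X}$ values of $n$. So
$\sum_{p>y}\chi(p)/p=o(1)$ for all but $O(X^{3/5})$ of them. For odd $p$ we have
\[
\log\alpha_p(n)=\frac1p\Big(\frac{-n}p\Big)
+O\Big(\frac1{p^2}+\frac{1_{p\mid n}}p\Big),
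\]
and $(\frac{-n}p)=\chi(p)$ unless $p\mid n$. Since
$\sum_{p>y,\,p\mid n}1/p=o(1)$, the lemma follows from \eqref{eq:mass}.
\end{proof}

For the exceptional $n$ a crude bound is enough. We obtain it by slicing a cap
with rational planes, in the manner of Bourgain and Rudnick \cite{BR}.

\begin{lem}\label{lem:cap}
Let $x_0\in\cE(n)$ and $1\le Y\le\sqrt n$. The number of $x\in\cE(n)$ with
$|x-x_0|\le Y$ is $\ll n^\eps Y^{2/3}(1+Y^2/\sqrt n)$.
\end{lem}

\begin{proof}
By Minkowski's theorem there is a nonzero $c\in\Z^3$ with
$|c\cdot\hat x_0|\le Y^{2/3}$ and $|c\times\hat x_0|\le2Y^{-1/3}$. We have
$|(x-x_0)\cdot\hat x_0|\le Y^2/\sqrt n$, so the integer $c\cdot x$ takes
$\ll Y^{2/3}(1+Y^2/\sqrt n)$ values.

Given this value, $x$ is determined by $c\times x$. This vector lies in the rank
two lattice $c^\perp\cap\Z^3$ and has squared length $|c|^2n-(c\cdot x)^2$. A
positive definite integral binary quadratic form represents a positive integer
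$l$ in $O(l^\eps)$ ways, uniformly in the form. So there are $O(n^\eps)$ choices
for $x$.
\end{proof}

Since $N_n=n^{1/2+o(1)}$, Lemma \ref{lem:cap} shows that $\cR_k(n;f)$ and
$\widetilde\cR_k(n;f)$ are at most $X^{1/3+o(1)}$. The exceptions in Lemma
\ref{lem:euler} therefore contribute at most $X^{14/15+o(1)}=o(H)$ to either
sum.

\subsection{Comparing the two normalizations}
Let $n$ be a non-exceptional integer in the range of $\sum'$. Let $j\ge0$ be the
integer with $j\kappa\le\theta(n)<(j+1)\kappa$, so that $j\ll_\kappa\log\log y$.
By Lemma \ref{lem:euler} we have
$|\log(N_n/\widetilde N_n)|\ll(j+1)\kappa$, and this is at most $j+1$ because
$\kappa$ is small.

The derivative of $N^{-1}f(\zeta,\sqrt{N/4\pi}\,\bu)$ with respect to $\log N$
is $O(1/N)$, and it vanishes unless $|\bu|\ll N^{-1/2}$. Hence
\begin{equation}\label{eq:compare}
|\cR_k(n;f)-\widetilde\cR_k(n;f)|\ll\frac{\kappa e^{2j}}{\fa_b\sqrt X}\,
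T\big(n;Ce^{j/2}\fa_b^{-1/2}X^{1/4}\big),
\end{equation}
where $C$ depends only on $f$. The indicator function of the integers $n$ that
belong to a given $j$ is at most $\phi_j$, where
\[
\phi_0=1_b,\qquad
\phi_j=1_b\cdot\Big(\frac2{j\kappa}\Big)^{2j}\big(\theta_1^{2j}+\theta_2^{2j}\big)
\quad(j\ge1).
\]
Since $y^{2j}=X^{o(1)}$, the bound \eqref{eq:upper} applies to $\phi_j$,
uniformly in $j$.

Restrict $\mathfrak m_k$ to the class $b$ and normalize it to be a probability
measure. The terms of $\theta_1$ are then independent, and so are those of
$\theta_2$. The term indexed by $p$ is bounded by $1/p$, and its mean is
$O(p^{-2})$ because $\alpha_p=1+O(1/p)$. By Hoeffding's inequality, the $2j$th
moments of $\theta_1$ and $\theta_2$ are at most $(C_1j/z)^j$. Therefore
\[
\fS_k(\phi_j)\le(C_2\kappa)^j\,\fS_k(1_b),
\]
where $C_1$ and $C_2$ are absolute. Combining this with \eqref{eq:class},
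\eqref{eq:upper} and \eqref{eq:compare}, we obtain
\[
{\sum}'\,|\cR_k(n;f)-\widetilde\cR_k(n;f)|
\ll\frac{\kappa H}m\sum_{j\ge0}(C_2e^4\kappa)^j+o(H)\ll\frac{\kappa H}m .
\]
So \eqref{eq:tilde} also holds with $\cR_k$ in place of $\widetilde\cR_k$.
Summing over the $m/m_0$ classes $b$ and letting $\kappa\to0$ proves Theorem
\ref{thm:triple}. \qed

\section{Concluding the proofs}

By approximation from above and below, Theorem \ref{thm:triple} also holds when
$f$ is the indicator function of a product of balls or spherical shells centered
at the origin in the variables $u_i$.

\begin{proof}[Proof of Theorem \ref{thm:nn}]
We first fix an admissible class $a\Mod{m_0}$. Choose $n$ uniformly from the
elements of this class in $(X,X+H]$, and then choose $x$ uniformly from
$\cE(n)$. Let $A$ and $B$ be the numbers of $x'\in\cE(n)$ for which
$N_n|\hat x'-\hat x|^2/4$ lies in $(0,s]$ and in $(s,t]$ respectively. Theorem
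\ref{thm:triple} gives
\[
\mathbb EA\to s,\quad\mathbb EA^2\to s+s^2,\quad\mathbb EB\to t-s,\quad
\mathbb E\,AB\to s(t-s),\quad\mathbb E\,B(B-1)\to(t-s)^2 .
\]
The event $s<N_nd_x^2/4\le t$ is the event that $A=0$ and $B\ge1$, and
\[
B-AB-\tfrac12B(B-1)\le1_{A=0,\,B\ge1}\le B .
\]
Taking expectations gives the first two inequalities of the theorem for the
average over this class. The third is trivial for $s=0$. For $s>0$ it follows
from $\mathbb P(A\ge1)\ge(\mathbb EA)^2/\mathbb EA^2\to s/(1+s)$.

For fixed $z$, the admissible integers that are not divisible by $p^2$ for any
$p\le z$ form a finite union of such classes. Only $O(H/z+\sqrt X)$ of those in
$(X,X+H]$ fail to be square free. Each $\mu_n$ is a probability measure, so the
theorem follows on letting $z\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:almostall}]
Write $N=N_n$ and $B(\zeta,r)=\{\zeta'\in S^2:|\zeta'-\zeta|\le r\}$. This cap
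has measure $r^2/4$ for $r\le2$. Fix $\lambda\ge1$ and let
$r_0=2\sqrt{\lambda/N}$. Let $Z(\zeta)$ be the number of $x\in\cE(n)$ with
$\hat x\in B(\zeta,r_0)$. Then $\int Z\,d\sigma=\lambda$, and
\[
\int Z(Z-1)\cdots(Z-k+1)\,d\sigma
=\frac1N\sumstar_{x_1,\dots,x_k\in\cE(n)}
N\sigma\Big(\bigcap_iB(\hat x_i,r_0)\Big).
\]
For $u_i\in\zeta^\perp$, let $f_\lambda(\zeta,\bu)$ be the area of the
intersection of the discs of area $\lambda$ in $\zeta^\perp$ centered at
$0,u_1,\dots,u_{k-1}$. Extend it to a continuous function of compact support.
The summand above equals that of $\cR_k(n;f_\lambda)$, up to an error that is
uniformly $o(1)$ and vanishes unless the rescaled differences are
$O_\lambda(1)$. Also $\cP_k(f_\lambda)=\lambda^k$.

Put $\varrho=Z/\lambda$, and average over the admissible $n\in(X,2X]$. By
Theorem \ref{thm:triple}, the averages of $\int\varrho^2$ and $\int\varrho^3$
tend to $1+\lambda^{-1}$ and $1+3\lambda^{-1}+\lambda^{-2}$. Since
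\[
|\varrho-1|^3\le(\varrho-1)^2(\varrho+1)=\varrho^3-\varrho^2-\varrho+1,
\]
the average of $\|\varrho-1\|_3^3$ is at most $3/\lambda+o(1)$. Hence
$\|\varrho-1\|_3\le\lambda^{-1/6}$ outside a set of admissible integers of upper
relative density at most $3\lambda^{-1/2}$.

Take $n$ outside this set, and $r\le2$ with $Nr^2\ge\psi(n)$, so that
$r_0=o(r)$. Let $Z_r(x)$ be the number of $x'\in\cE(n)$ with
$|\hat x'-\hat x|\le r$, and let
$\varrho_r(\zeta)=\int_{B(\zeta,r)}\varrho\,d\sigma$. For
$\zeta\in B(\hat x,r_0)$, the triangle inequality gives
\[
N\varrho_{r-2r_0}(\zeta)\le Z_r(x)\le N\varrho_{r+2r_0}(\zeta).
\]
We square this, average over $\zeta\in B(\hat x,r_0)$ and sum over $x$, to get
\[
N^3\int\varrho\,\varrho_{r-2r_0}^2\,d\sigma\le\sum_{x\in\cE(n)}Z_r(x)^2
\le N^3\int\varrho\,\varrho_{r+2r_0}^2\,d\sigma .
\]
Averaging over caps of a given radius does not increase the $L^3$ norm of
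$\varrho-1$. So by H\"older's inequality both bounds equal
\[
N^3(r^2/4)^2\big(1+O(\lambda^{-1/6})+o(1)\big),
\]
uniformly in $r$.

The number of triples in the theorem is $\sum_x(Z_r(x)-1)(Z_r(x)-2)$. By the
Cauchy--Schwarz inequality, it differs from $\sum_xZ_r(x)^2$ by
$O(N^2r^2)=o(N^3r^4)$. Letting $\lambda$ tend to infinity sufficiently slowly
with $n$ gives the required density one subsequence.
\end{proof}

\end{document}
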